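\documentclass[12pt,notitlepage]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{esint}
\usepackage[margin=1in]{geometry}

\newcommand{\mz}{\mathbb Z}
\newcommand{\mr}{\mathbb R}
\newcommand{\mc}{\mathbb C}
\newcommand{\mh}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\cV}{\mathcal V}
\newcommand{\cI}{\mathcal I}
\newcommand{\cB}{\mathcal B}
\newcommand{\bn}{\mathbf n}
\newcommand{\bd}{\mathbf d}
\newcommand{\bh}{\mathbf h}
\DeclareMathOperator*{\Av}{\mathbb E}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Op}{Op}

\theoremstyle{plain}
\newtheorem{mytheo}{Theorem}[section]
\newtheorem{mycoro}[mytheo]{Corollary}
\newtheorem{mylemma}[mytheo]{Lemma}
\newtheorem{myprop}[mytheo]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{The thirty-second moment of the sup norm of Eisenstein series}
\author{Claude}
\date{Autonomous unpublished manuscript}
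\maketitle

\section{Introduction}
Write $E(z,s)$ for the real-analytic Eisenstein series of $PSL_2(\mz)$, and fix a compact set $K\subset\mh$. Call points $(z_r,t_r)\in K\times[T,2T]$ \emph{well spaced} if $T|z_r-z_{r'}|+|t_r-t_{r'}|\geq1$ for $r\neq r'$.
\begin{mytheo}\label{thm:main}
For $T\geq1$,
\begin{equation}\label{eq:moment}
\int_T^{2T}\max_{z\in K}|E(z,1/2+it)|^{32}\,dt\ll_{K,\eps}T^{10+\eps}.
\end{equation}
More generally, any $R$ well spaced points satisfy
\begin{equation}\label{eq:discrete}
\sum_{r\leq R}|E(z_r,1/2+it_r)|^{32}\ll_{K,\eps}T^{9+\eps}(T+R).
\end{equation}
\end{mytheo}
\begin{mycoro}\label{coro:main}
For every $T\geq1$,
\begin{equation}\label{eq:pointwise}
\max_{z\in K}|E(z,1/2+iT)|\ll_{K,\eps}T^{5/16+\eps}.
\end{equation}
Moreover, let $9/32<\theta\leq5/16$.
\begin{enumerate}
\item We have $\max_{z\in K}|E(z,1/2+it)|\leq t^\theta$ for all $t\in[T,2T]$ outside a set of measure $O(T^{10-32\theta+\eps})$. In particular, the exponent $9/32+\eps$ holds for a set of $t$ of density one.
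\item The points $z\in\mh$ with $\limsup_{t\to\infty}\log|E(z,1/2+it)|/\log t\geq\theta$ form a set of Hausdorff dimension at most $10-32\theta$.
\end{enumerate}
\end{mycoro}
Young \cite{Young} proved \eqref{eq:pointwise} with the exponent $3/8$, by the amplification method of Iwaniec and Sarnak \cite{IS}. Blomer \cite{Blomer}, building on work of Titchmarsh \cite{Titchmarsh}, obtained
\begin{equation}\label{eq:Blomer}
\max_{z\in K}|E(z,1/2+iT)|\ll_{K,\eps}T^{1/3+\eps},
\end{equation}
which appears to be the best published bound valid on all of $K$. There are also results in the level aspect, over number fields, and with uniformity in $z$ \cite{HuangXu} \cite{Assing} \cite{Nordentoft}, as well as mean square bounds in $t$ at a fixed point \cite{KKL}. Bourgain's exponent $13/84$ for the zeta function \cite{Bourgain} corresponds to $13/42$ here, but his method requires a point such as $z=i$, where $E$ factors into series of degree one.

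The estimate \eqref{eq:moment} is related to \eqref{eq:pointwise} as Heath-Brown's twelfth moment \cite{HeathBrown} is related to the Weyl bound: the whole interval $[T,2T]$ costs no more than a single value of $t$, although the point $z$ may move with $t$. The expected bound in \eqref{eq:pointwise} is $T^\eps$, which contains the Lindel\"of hypothesis for $\zeta_{\mathbb Q(i)}$. We fall well short of this, and in particular we do not obtain an exponent below $5/16$ for every $T$.

\section{Notation and summary of the method}
We write $e(x)=e^{2\pi ix}$, identify $\mr^2$ with $\mc$, and use $\Av$ and $\fint$ for averages. A smooth function depending on parameters is \emph{flat} if it and each of its derivatives are $O(1)$. Fix a smooth $\chi$, supported in $(-1,1)^2$, with $\sum_{n\in\mz^2}\chi(x-n)=1$. We may suppose that $T$ is large. For $x\in\mr^2\setminus\{0\}$ put
\begin{equation}
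L_zx=\frac{x_1z+x_2}{\sqrt{\im z}},\qquad Q_z(x)=|L_zx|^2,\qquad\psi_{z,t}(x)=\frac t{2\pi}\log Q_z(x),
\end{equation}
so that $2\zeta(2s)E(z,s)=\sum_{m\in\mz^2\setminus\{0\}}Q_z(m)^{-s}$ for $\re s>1$.

The plan is a two-dimensional form of the method of Bombieri and Iwaniec \cite{BI} \cite{Huxley}, into which Bourgain \cite{Bourgain} introduced decoupling. We cut the sum of $e(\psi_{z,t}(m))$ into pieces of relative size $T^{-1/5}$. Whatever $z$ and $t$ may be, each piece is essentially a value of one fixed theta function on a quotient of $\mr^4\rtimes Sp_4(\mr)$. For this way of viewing exponential sums, see Marklof and Welsh \cite{MW}.

There are then two tasks. The first is to bound the thirty-second moment of the theta function (Proposition \ref{prop:theta}). For this we alternate a decoupling inequality with the automorphy of the theta function, and control the cusp by the height functions of Eskin, Margulis, and Mozes \cite{EMM}; compare \cite{BGHM}. The second is to show that the pieces arising from all $z$ and $t$ seldom fall close together in the quotient (Lemma \ref{lemma:spacing}). This is our version of the second spacing problem.

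We use two results from harmonic analysis. One is Lemma \ref{lemma:Schippa} below. The other is the Kakeya--Brascamp--Lieb inequality \cite[Theorem 1.2]{BBFL}, combined with the finiteness criterion of \cite{BCCT}. Let $\pi_1,\dots,\pi_m:\mr^n\to\mr^{n'}$ be linear surjections, with $mn'\geq n$, such that
\begin{equation}\label{eq:BL}
\Av_j\dim\pi_jV\geq\frac{n'}n\dim V\quad\text{for every subspace }V\subset\mr^n.
\end{equation}
Let $\mathcal S_j$ be a finite set of $\varrho$-neighborhoods of affine subspaces whose directions lie in a sufficiently small fixed neighborhood of $\ker\pi_j$. Then for $0<\varrho\leq1$ and weights $c_S\geq0$,
\begin{equation}\label{eq:KBL}
\int_{|x|\leq1}\prod_j\Big(\sum_{S\in\mathcal S_j}c_S1_S(x)\Big)^{\frac n{mn'}}dx\ll\varrho^{-\eps}\prod_j\Big(\varrho^{n'}\sum_{S\in\mathcal S_j}c_S\Big)^{\frac n{mn'}}.
\end{equation}

\section{Preliminary estimates}
\begin{mylemma}\label{lemma:AFE}
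For $z\in K$ and $T\leq t\leq2T$,
\begin{equation}
E(z,1/2+it)\ll T^\eps\Big(1+\sum_M|S_M(z,t)|\Big),\qquad S_M(z,t)=\frac1M\sum_{m\in\mz^2}a_{z,t,M}\Big(\frac mM\Big)e(\psi_{z,t}(m)).
\end{equation}
Here $1\leq M\leq T^{1/2+\eps}$ runs over powers of $2$, and $a_{z,t,M}$ is flat and supported in $1/2\leq|x|\leq2$.
\end{mylemma}
\begin{proof}
The approximate functional equation (see \cite[\S2]{Blomer} and \cite[Proposition 5.4]{IK}) gives
\[
\zeta(1+2it)E(z,1/2+it)\ll1+\Big|\sum_{m\neq0}Q_z(m)^{-1/2+it}V_t(Q_z(m))\Big|,
\]
where $y^jV_t^{(j)}(y)\ll_{j,A}(1+y/T)^{-A}$. Insert a dyadic partition of unity in $|m|$, and use $1/\zeta(1+2it)\ll\log T$.
\end{proof}

\begin{mylemma}\label{lemma:short}
If $M\leq T^{3/10}$, then $S_M(z,t)\ll T^{9/32}$.
\end{mylemma}
\begin{proof}
By the trivial bound we may suppose that $M>T^{9/32}$. Let $X=(M^4/T)^{1/7}$. Two applications of van der Corput's inequality give
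\[
|S_M/M|^4\ll X^{-4}+X^{-6}M^{-2}\sum_{0<|h_1|\leq X}\ \sum_{0<|h_2|\leq X^2}|\Sigma(h_1,h_2)|,
\]
where $\Sigma(h_1,h_2)$ has a flat weight in $x=m/M$, and its phase is the second difference of $\psi_{z,t}=\frac t\pi\re\log L_z$. Put $F=T|h_1||h_2|/M^2$. Up to $FX^2/M$ times a flat function, this phase is
\[
-\frac t{\pi M^2}\re\frac{L_zh_1\,L_zh_2}{(L_zx)^2}.
\]
The Hessian determinant of the real part of a holomorphic function $\phi$ is $-|\phi''|^2$, so ours has size $F^2$. Poisson summation and stationary phase now give $\Sigma\ll M^2F^{-1}(1+F/M)^2\ll F+M^2/F$. Hence
\[
|S_M/M|^4\ll X^{-4}+TX^3M^{-4}+M^2T^{-1}X^{-3}\ll X^{-4},
\]
and $S_M\ll T^{1/7}M^{3/7}\leq T^{19/70}\leq T^{9/32}$.
\end{proof}

\begin{mylemma}\label{lemma:Hessian}
At every $x\neq0$, the Hessians in $x$ of $\log Q_z(x)$ and of its derivatives with respect to $\re z$ and $\im z$ are linearly independent.
\end{mylemma}
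\begin{proof}
The determinant of $Q_z$ is constant. So in the variable $v=L_zx$ the three functions span the same complex space as $\log(v\bar v)$, $v/\bar v$, $\bar v/v$. By homogeneity we may take $v=1$. There the operators $(\partial^2,\partial\bar\partial,\bar\partial^2)$ give the independent vectors $(-1,0,-1)$, $(0,-1,2)$, $(2,-1,0)$.
\end{proof}

\section{A decoupling inequality}
Let $\cV_4$ be the real span of the monomials of degrees $1,2,3$ in $\re\eta$ and $\im\eta$, together with $\re\eta^4$, $\im\eta^4$, and $|\eta|^4$. Let $\cV_k$ be the subspace of degree at most $k$, and $\mathcal H_k\subset\cV_k$ the subspace of harmonic polynomials. Modulo constants, these spaces are invariant under translations and dilations of $\eta$. Write $n_k=\dim\cV_k$, and let $p_k$ be the sum of the degrees in a homogeneous basis. Thus
\[
(n_1,\dots,n_4)=(2,5,9,12),\qquad(p_1,\dots,p_4)=(2,8,20,32).
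\]
For $r\geq2$ define $q(r)$ by $1/q(r)=4/15+7/(15r)$. Then $q$ is increasing, $2\leq q(r)\leq r$, and
\begin{equation}\label{eq:q}
q(32)=\frac{32}9,\qquad\frac1{q(p_k)}\leq\frac{k(k+1)}{2p_k}\quad(1\leq k\leq4).
\end{equation}

Let $\cV$ be one of the above spaces, and let $\theta$ run over the dyadic squares of side $\delta$ in $[0,1]^2$, with centers $c_\theta$. Fix $C\geq1$. Schwartz functions $f_\theta$ on $\cV$ are \emph{admissible} if $\widehat{f_\theta}$ is supported in the convex set
\[
\Big\{\lambda\in\cV^*:\ |\lambda(P)-P(c_\theta)|\leq C\sum_{|\nu|\geq1}\delta^{|\nu|}|\partial^\nu P(c_\theta)|\ \text{ for all }P\in\cV\Big\}.
\]
Implied constants may depend on $C$. The following is decoupling for the complex moment curve \cite[Theorem 1.3]{Schippa}.
\begin{mylemma}\label{lemma:Schippa}
Admissible functions on $\mathcal H_k$ satisfy $\|\sum_\theta f_\theta\|_{k(k+1)}\ll\delta^{-\eps}(\sum_\theta\|f_\theta\|_{k(k+1)}^2)^{1/2}$.
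\end{mylemma}
\begin{myprop}\label{prop:dec}
Let $1\leq k\leq4$, $p=p_k$, and $q=q(p)$. Admissible functions on $\cV_k$ satisfy
\begin{equation}\label{eq:dec}
\Big\|\sum_\theta f_\theta\Big\|_p\ll\delta^{-1-\eps}\Big(\Av_\theta\|f_\theta\|_p^q\Big)^{1/q}.
\end{equation}
\end{myprop}
For $k\leq3$ these are Parsell--Vinogradov systems. The space $\cV_4$ is not spanned by real monomials, so it is not covered by \cite{GZ} or \cite{GZK}, and we give a proof. Its structure is that of Bourgain, Demeter, and Guth \cite{BDG}, as developed by Guo and Zhang \cite{GZ} and by Guo and Zorin-Kranich \cite{GZK}.

We use three standard operations on such inequalities. They may be \emph{rescaled} from $[0,1]^2$ to any dyadic subsquare. They may be \emph{interpolated} with the triangle inequality in $L^\infty$, since smooth Fourier projections onto the above convex sets are bounded on every $L^r$. They may also be \emph{localized}, as follows. Let $w_L$ be the probability density on $\cV$ proportional to $(1+\|P\|/L)^{-100}$, and put
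\[
\|f\|_{r,L,P}=(|f|^r*w_L)(P)^{1/r}.
\]
An $\ell^qL^r$ inequality with $q\leq r$, known for $\cV_l$ or $\mathcal H_l$, then holds on $\cV_k$ for $k\geq l$ with the norms $\|\cdot\|_{r,L,P}$, provided $L\gg\delta^{-l}$. To see this, multiply by a band-limited Schwartz function adapted to a ball of radius $L$, apply the inequality on each coset of the subspace, and use Minkowski's inequality and $w_L*w_L\ll w_L$.

By a \emph{curve} we mean the zero set of a nonzero real polynomial of degree at most $15$. A nonempty collection $\cI$ of closed dyadic squares of equal size is \emph{broad} if no curve meets more than $|\cI|/60$ of them. Define $\pi^l_\eta:\cV_k\to\mr^{n_l}$ by $\pi^l_\eta P=(\partial^\nu P(\eta))_{1\leq|\nu|\leq l}$.
\begin{mylemma}\label{lemma:BL}
If $1\leq l<k\leq4$, $\cI$ is broad, and $\eta_I\in I$ for $I\in\cI$, then the maps $\pi^l_{\eta_I}$ satisfy \eqref{eq:BL}.
\end{mylemma}
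\begin{proof}
We complexify and work modulo constants. In the variables $X=\eta$, $Y=\bar\eta$, the space $\cV_k$ is spanned by monomials, the quartic ones being $X^4,Y^4,X^2Y^2$. Let $h=\dim V$, with $0<h<n_k$.

Suppose first that $l\leq2$, and let $d$ be the generic rank of $\pi^l_\eta$ on $V$. The $h$-dimensional subspaces of generic rank at most $d$ form a projective variety. It is preserved by the connected solvable group of substitutions $(X,Y)\mapsto(aX+b,a'Y+b')$, so by Borel's fixed point theorem it contains an invariant subspace. Such a subspace is spanned by a set of monomials closed under taking nonconstant divisors, and its rank is the number of these monomials of degree at most $l$.

If all monomials of degree at most $l$ occur, the rank is $n_l$. Otherwise it is at least $lh/k$. Indeed, this is clear when only pure powers occur. In the remaining case $l=2$, $XY$ occurs, and one square, say $Y^2$, does not. The monomials of higher degree are then among $X^3,X^2Y,X^4$; there are at most $k-1$ of them, and they force $X,Y,XY,X^2$ to occur. Since $l/k>n_l/n_k$, in all cases $d>n_lh/n_k$, and so $d\geq n_lh/n_k+1/12$. As $d\leq5$, a nonzero minor of order $d$ defines a curve. The average rank at the points $\eta_I$ is therefore at least $d-5/60$, as required.

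Now let $l=3$ and $k=4$. Filter $\cV_4$ by the span of the powers of $X$, and then by the span of all pure powers. The three graded pieces have dimension $4$. The kernel of $\pi^3_\eta$ is spanned by $(X-\eta)^4$, $(Y-\bar\eta)^4$, and $(X-\eta)^2(Y-\bar\eta)^2$. It induces a line in each graded piece, with coordinates
\[
(1,\eta,\eta^2,\eta^3),\qquad(1,\bar\eta,\bar\eta^2,\bar\eta^3),\qquad(1,\eta,\bar\eta,\eta\bar\eta)
\]
in suitable bases. A proper subspace of a graded piece contains this line only for $\eta$ on a curve. So any subspace of a graded piece meets the line, on average over $I$, in at most a quarter of its own dimension. Summing over the graded pieces of $V$ gives $\Av_I\dim(V\cap\ker\pi^3_{\eta_I})\leq h/4$, which is \eqref{eq:BL}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dec}]
The case $k=1$ is Plancherel's theorem, and we use induction on $k$. For a dyadic square $\tau$ of side $\varrho\geq\delta$, put $f_\tau=\sum_{\theta\subset\tau}f_\theta$ and $F_\tau=f_\tau/\varrho$. Normalize so that $\Av_\theta\|F_\theta\|_p^q=1$. Let $D(\delta)\leq\delta^{-1}$ be the supremum of $\|\sum f_\theta\|_p$, and let $\gamma=\limsup_{\delta\to0}\log D(\delta)/\log(1/\delta)$. Suppose for a contradiction that $\gamma>0$.

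For a broad collection $\cI$ and $2\leq r\leq p$, define
\[
A_r(\varrho,L)=\Big\|\prod_{I\in\cI}\Big(\Av_{\tau\subset I}\|F_\tau\|_{r,L,P}^{q(r)}\Big)^{\frac1{q(r)|\cI|}}\Big\|_{L^p(dP)},
\]
where $\tau$ has side $\varrho$, rounded to a power of $2$. For $0<b\leq s<1$, let $a_r(b,s)$ be the infimum of those $a$ such that $A_r(\delta^b,\delta^{-s})\ll_{\cI}\delta^{-a}$ as $\delta\to0$, for every broad $\cI$ and all normalized admissible families.

We first show that
\begin{equation}\label{eq:BG}
\gamma\leq13s+a_r(b,s).
\end{equation}
Fix a large power of two $J$, and let $I$ run over the squares of side $1/J$. A collection $\mathcal N$ of these squares meeting one curve has $O(J)$ members. Interpolating Lemma \ref{lemma:Schippa}, localizing, and then using H\"older's inequality and \eqref{eq:q}, we obtain
\begin{equation}\label{eq:narrow}
\Big\|\sum_{I\in\mathcal N}f_I\Big\|_{p,J^k,P}\ll J^{\frac12-\frac{k(k+1)}{2p}+\eps}\Big(\sum_{I\in\mathcal N}\|f_I\|_{p,J^k,P}^2\Big)^{1/2}\ll J^\eps\Big(\Av_I\|F_I\|_{p,J^k,P}^q\Big)^{1/q}.
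\end{equation}
Let $\|\cdot\|_B$ be the normalized $L^p$ norm on the ball $B$ of center $P$ and radius $J^k$. The squares with $\|f_I\|_B<J^{-2}\max_{I'}\|f_{I'}\|_B$ together contribute no more than the right side of \eqref{eq:narrow}. As long as the remaining collection is nonempty and not broad, remove from it all squares meeting a curve that meets more than $1/60$ of it. After $O(\log J)$ steps we are left with nothing, or with a broad $\cI$, which contributes at most $J^4\prod_{I\in\cI}\|f_I\|_B^{1/|\cI|}$. Since $f_\tau$ has bounded spectrum, $\|f_\tau\|_B\ll_JL^{12}\|f_\tau\|_{r,L,P}$. Taking $L^p$ norms in $P$ and rescaling gives
\[
D(\delta)\leq C_\eps J^{2\eps}D(J\delta)+O_{J,\eps}(\delta^{-13s-a_r(b,s)-\eps}).
\]
Iterate this with $J$ large. As $\gamma>0$, we obtain \eqref{eq:BG}.

Put $r_l=pn_l/n_k$, so that $r_k=p$ and $p_l<r_l<r_{l+1}$ for $l<k$. By H\"older's inequality, $A_r$ increases with $r$ and $\log A_r$ is convex in $1/r$; here we use that $1/q(r)$ is affine in $1/r$. We claim also that, for $l<k$,
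\begin{align}
a_p(b,s)&\leq\gamma(1-b),\label{eq:a1}\\
a_{p_l}(s/(l+1),s)&\leq a_{p_l}(s/l,s),\label{eq:a2}\\
a_{r_l}(b,lb)&\leq a_{r_l}(b,(l+1)b).\label{eq:a3}
\end{align}
The first follows from the inequalities of H\"older and Minkowski and from rescaling. The second is the inductive hypothesis for $\cV_l$, rescaled and localized.

For \eqref{eq:a3}, write $r=r_l$, $\varrho=\delta^b$, $L=\varrho^{-l}$, and $L'=L/\varrho$. Let $B$ be a ball of center $P_0$ and radius $L'$, and put $x_\tau(P)=\|F_\tau\|_{r,L,P}$ and $y_\tau=\|F_\tau\|_{r,L',P_0}$. The spectrum of $F_\tau$ is bounded, and its restriction to $\ker\pi^l_{c_\tau}$ has diameter $O(1/L')$. Hence $|F_\tau|^r\ll|F_\tau|^r*\phi$, where $\phi$ is a rapidly decaying probability density spread over distance $L'$ along this kernel and distance $1$ across it. Cover $B$ by boundedly overlapping $L$-neighborhoods $S$ of translates of the kernel. The function $|F_\tau|^r*\phi*w_L$ is essentially constant on each $S\cap2B$. Therefore, on $B$,
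\[
x_\tau^r\leq\sum_Sc_S1_S,\qquad\text{with}\qquad\varrho^{n_l}\sum_Sc_S\ll y_\tau^r.
\]
Ignoring any $\tau$ with $F_\tau=0$, H\"older's inequality gives
\[
\Big(\Av_{\tau\subset I}x_\tau^{q(r)}\Big)^{1/q(r)}\leq\Big(\Av_{\tau\subset I}x_\tau^ry_\tau^{q(r)-r}\Big)^{1/r}\Big(\Av_{\tau\subset I}y_\tau^{q(r)}\Big)^{1/q(r)-1/r}.
\]
Since $p/r=n_k/n_l$, we may apply \eqref{eq:KBL} to the product over $I$ of the first factors. Its hypothesis holds by Lemma \ref{lemma:BL}, after dividing the compact squares $I$ into $O_{\cI}(1)$ parts. This yields
\[
\fint_B\prod_I\Big(\Av_{\tau\subset I}x_\tau^{q(r)}\Big)^{\frac p{q(r)|\cI|}}\ll\varrho^{-\eps}\prod_I\Big(\Av_{\tau\subset I}y_\tau^{q(r)}\Big)^{\frac p{q(r)|\cI|}},
\]
and integrating over $P_0$ proves \eqref{eq:a3}.

Finally, for $1\leq l\leq k$ let $G_r(l)=\liminf_{s\to0}(\gamma-a_r(s/l,s))/s$. By \eqref{eq:BG} and \eqref{eq:a1}, $\gamma/l\leq G_r(l)\leq13$. The function $G_r(l)$ is concave in $1/r$ and non-increasing in $r$, and
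\begin{equation}\label{eq:G}
G_{p_l}(l+1)\geq G_{p_l}(l),\qquad lG_{r_l}(l)\geq(l+1)G_{r_l}(l+1)\qquad(l<k).
\end{equation}
Compare it with
\[
g_r(l)=\frac1l+\frac{n_l-p_l/l}r-\frac{n_k}p.
\]
Because $p_{l+1}-p_l=(l+1)(n_{l+1}-n_l)$, the function $g$ satisfies \eqref{eq:G} with equality. Also $g_p(k)=0$, $g_r(1)$ is independent of $r$, and $g$ is positive at the pairs $(r,l)=(p_l,l),(r_l,l)$ with $l<k$. Let $\lambda$ be the minimum of $G/g$ over these pairs, and put $\Delta=G-\lambda g$. Then $\Delta$ is concave in $1/r$, satisfies \eqref{eq:G}, is nonnegative at all these pairs, and vanishes at one of them.

On the other hand, $\Delta_{r_k}(k)>0$. If $\Delta_{r_{l+1}}(l+1)>0$, then concavity between $p_l$ and $r_{l+1}$ gives $\Delta_{r_l}(l+1)>0$, whence $\Delta_{r_l}(l)>0$. So $\Delta_{r_l}(l)>0$ for all $l$. It follows that $\Delta_{p_l}(l)>0$ as well, by concavity between $p_{l-1}$ and $r_l$ if $l\geq2$, and by monotonicity if $l=1$. This is a contradiction.
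\end{proof}

We also need a perturbed form of the case $k=2$.
\begin{mycoro}\label{coro:quadratic}
Let $\Psi$ be a flat map to $\mr^5$, defined near a fixed compact set $\mathcal O\subset\mr^2$, whose five partial derivatives of orders one and two have determinant $\gg1$ in absolute value. For small $\sigma$ and $x_0\in\mathcal O\cap\sigma\mz^2$, let $f_{x_0}(X)=\sum_xc_{x_0,x}e(X\cdot\Psi(x))$ be a finite sum over points $x=x_0+O(\sigma)$, with $\sum_x|c_{x_0,x}|\leq\sigma^{-10}$. Then for every ball $B$ of radius $\asymp\sigma^{-2}$,
\[
\fint_B\Big|\sum_{x_0}f_{x_0}\Big|^{32}\ll\sigma^{-56-\eps}\Big(\sigma^2\sum_{x_0}\Big(\fint_{2B}|f_{x_0}|^{32}\Big)^{1/16}\Big)^{16}+\sigma^{100}.
\]
\end{mycoro}
\begin{proof}
Consider first functions $f_\theta$ with spectra within $O(\delta^2)$ of the $O(\delta)$-pieces of the tangent planes of $\Psi$ over squares $\theta$ of side $\delta$. On a square of side $\varrho$, the map $\Psi$ is within $O(\varrho^3)$ of an affine image of $(x_1,x_2,x_1^2,x_1x_2,x_2^2)$. So \eqref{eq:dec} with $k=2$ passes from side $\varrho$ to side $\max(\delta,\varrho^{3/2})$. Start at $\varrho=\delta^\eps$ and iterate, as in Pramanik and Seeger \cite{PS}. This gives $\|\sum f_\theta\|_8\ll\delta^{-1-O(\eps)}(\delta^2\sum\|f_\theta\|_8^8)^{1/8}$. Interpolation with $\|\sum f_\theta\|_\infty\leq\sum\|f_\theta\|_\infty$, followed by H\"older's inequality, gives
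\[
\Big\|\sum f_\theta\Big\|_{32}\ll\delta^{-7/4-O(\eps)}\Big(\delta^2\sum\|f_\theta\|_{32}^2\Big)^{1/2}.
\]
Now cover $B$ by balls of radius $\sigma^{-2+2\eps}$. On each, multiply by an adapted band-limited Schwartz function, which is negligible outside $2B$. Apply the last bound with $\delta=\sigma^{1-\eps}$, and pass to side $\sigma$ by the triangle inequality.
\end{proof}

\section{An integral bound for theta functions}
Let $G=\mr^4\rtimes Sp_4(\mr)$ act by affine maps on pairs $(x,\xi)\in\mr^2\times\mr^2$, and write $\dot g$ for the linear part of $g$. Let $\rho$ be the Schr\"odinger--Weil representation on $L^2(\mr^2)$, defined up to scalars of modulus one. Let $\Op$ be the Weyl quantization, with $\Op(\xi_j)=(2\pi i)^{-1}\partial_j$. For polynomials $P$ we have \cite{Folland}
\begin{equation}\label{eq:Egorov}
\rho(g)^{-1}\Op(P)\rho(g)=\Op(P\circ g),
\end{equation}
and if $P$ is real of degree at most $2$, then $e(\Op P)$ belongs to $\rho(G)$. Let $\Gamma$ be the lattice of integral elements of $G$ with $\dot\gamma\equiv1\pmod2$. By the theta transformation formula,
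\[
\Theta(g,f)=\Big|\sum_{m\in\mz^2}(\rho(g)f)(m)\Big|
\]
is a function on $\Gamma\backslash G$ for each Schwartz function $f$. We give this quotient its invariant probability measure.

Let $\alpha(g)$ be the number of points of the lattice $\dot g^{-1}\mz^4$ in the unit ball, and let $1/\alpha_i(g)$ be the least covolume of a sublattice of rank $i$. The lattice is isometric to its dual, so $\alpha_3=\alpha_1$ and $\alpha_0=\alpha_4=1$. By Minkowski's second theorem,
\begin{equation}\label{eq:alpha}
\alpha\asymp\max(1,\alpha_1,\alpha_2),\qquad\alpha(gh)\ll\|\dot h\|^2\alpha(g).
\end{equation}

In the complex coordinates $x=x_1+ix_2$ and $w=\xi_1-i\xi_2$, the group $SL_2(\mc)$ acts symplectically on $(x,w)$. Put
\[
\bn(\zeta)=\begin{pmatrix}1&0\\\zeta&1\end{pmatrix},\quad\bn'(\zeta)=\begin{pmatrix}1&\zeta\\0&1\end{pmatrix},\quad\bd(\mu)=\begin{pmatrix}\mu&0\\0&\mu^{-1}\end{pmatrix},\quad\bh(\eta,W)=\bn(2\eta)\bd(\sqrt W).
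\]
Thus $\rho(\bn(\zeta))$ multiplies by $e(\re\zeta x^2/2)$, and $\rho(\bd(\mu))f(x)=|\mu|^{-1}f(x/\mu)$. Also
\begin{equation}\label{eq:compose}
\bh(\eta,W)\bh(\eta',W')=\bh(\eta+\eta'/W,WW').
\end{equation}
For $H\geq1$ let
\[
f_{H,a}(x)=H^{-1}a(x/H)\,e\big(\re x^3/(3H)\big).
\]
We call this a \emph{cap} of size $H$ if every Schwartz seminorm of $a$ is $O(1)$. The maps $u_\eta(x,w)=(x+H\eta,\,w+2\eta x+H\eta^2)$ preserve the parabola $Hw=x^2$, and up to a phase
\begin{equation}\label{eq:renorm}
\rho\big(u_\eta\bd(\sqrt U)\big)f_{HU^{-3/2},a}=Uf_{H,a(U(\cdot-\eta))}.
\end{equation}

For a polynomial $P$ of degree at most $2$ on $\mr^4$, write $P_H(x,w)=P(x/H,w/H)$. Direct differentiation gives
\begin{equation}\label{eq:symbol}
\Op(P_H)f_{H,a}=f_{H,a'},\qquad a'(\eta)=P(\eta,\eta^2)a(\eta)+H^{-2}\mathcal Da(\eta),
\end{equation}
where $\mathcal D$ is a differential operator with polynomial coefficients, bounded uniformly in $H$. Modulo constants, the real polynomials $P(\eta,\eta^2)$ are exactly the elements of $\cV_4$. We fix a linear choice of lifts, use the same letter for $P\in\cV_4$ and its lift, and define $g_P\in G$ by $\rho(g_P)=e(\Op P_H)$. Then $\|\dot g_P^{\pm1}-1\|\ll_LH^{-2}$ for $\|P\|\leq L$.

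\begin{mylemma}\label{lemma:basic}
We have $\Theta(g,f_{H,a})\ll H\alpha(g)^{1/2}$, where the implied constant is a fixed Schwartz seminorm of $a$. For $P\in\cV_4$ with $\|P\|\leq L$,
\begin{equation}\label{eq:linearize}
\Theta(gg_P,f_{H,a})=\Theta(g,f_{H,e(P)a})+O_{L,a}\big(H^{-1}\alpha(g)^{1/2}\big).
\end{equation}
\end{mylemma}
\begin{proof}
Opening the square and applying Poisson summation gives
\[
\Theta(g,f)^2\leq\sum_{\lambda\in\dot g^{-1}\mz^4}|\langle\rho(\lambda)f,f\rangle|,
\]
where $\lambda$ acts as a translation. This is $O(\alpha(g))$ for $f$ in a bounded set of Schwartz functions. Now split $f_{H,a}$ by the functions $\chi(x-n)$. After a translation of $\mr^4$, the $n$-th piece has seminorms $O(H^{-1}(1+|n|/H)^{-10})$. Summing over $n$ gives the first bound.

Differentiating $e(s\Op P_H)f_{H,e((1-s)P)a}$ in $s$ and using \eqref{eq:symbol}, we find
\[
e(\Op P_H)f_{H,a}-f_{H,e(P)a}=\frac{2\pi i}{H^2}\int_0^1e(s\Op P_H)f_{H,\mathcal D(e((1-s)P)a)}\,ds.
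\]
The first bound and \eqref{eq:alpha} now give \eqref{eq:linearize}.
\end{proof}

\begin{mylemma}\label{lemma:caps}
If $\|\dot\omega-1\|\ll H^{-2}$ and $|\omega(0)|\ll H^{-1}$, then $\rho(\omega)$ preserves caps of size $H$. If $a$ is flat with bounded support and $s\ll H^{-1}$, then $\rho(\bn'(-s/2))$ sends
\[
H^{-1}a(\eta)\,e\big(H^2\re(\eta^3/3-s\eta^4/4)\big),\qquad\eta=x/H,
\]
to a cap of size $H$.
\end{mylemma}
\begin{proof}
The quantizations of the real and imaginary parts of $x/H$ and $Hw-x^2$ act on the amplitude of $f_{H,a}$ by multiplication and differentiation. So $f$ is a cap exactly when each word in these four operators sends $f$ to a function of $L^2$ norm $O(1)$. We check this using \eqref{eq:Egorov}.

Composition with $\omega$ changes the four polynomials by terms $P_H$ with $P$ bounded, and $\Op(P_H)$ preserves caps by \eqref{eq:symbol}. For the second assertion, \eqref{eq:symbol} holds with $\eta^2-s\eta^3$ in place of $\eta^2$. Composition with $\bn'(-s/2)$ turns $Hw-x^2$ into $H^2P_H$, where $P=w-(x-sw/2)^2$. It remains to note that $P(\eta,\eta^2-s\eta^3)$ has coefficients $O(s^2)=O(H^{-2})$.
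\end{proof}

\begin{mylemma}\label{lemma:EMM}
For $Y\gg1$ we have $\int_{|\zeta|\leq1}\alpha(g\bn(\zeta)\bd(\sqrt Y))^2\,d\zeta\ll Y^\eps\alpha(g)^2$, where $d\zeta$ is area measure.
\end{mylemma}
\begin{proof}
We follow \cite[\S5]{EMM}. Fix a large $U$, put $h_\zeta=\bn(\zeta)\bd(\sqrt U)$, and let $\zeta$ range over $[0,1]^2$. Then $h_\zeta^{-1}(x,w)=(U^{-1/2}x,U^{1/2}(w-\zeta x))$. We claim that
\begin{equation}\label{eq:linearEMM}
\int\|h_\zeta^{-1}v\|^{-2}d\zeta\ll\log U
\end{equation}
whenever $v$ is a unit vector or a unit decomposable bivector.

Let $v=(x,w)$ be a vector. If $|x|$ is small then $|w-\zeta x|\gg1$, and otherwise the integrand is $\ll(U^{-1}+U|\zeta-w/x|^2)^{-1}$. Next let $v=(x,w)\wedge(x',w')$, and put
\[
\phi(\zeta)=\im\big(\overline{(w-\zeta x)}(w'-\zeta x')\big)=A|\zeta|^2+\re(B\zeta)+C.
\]
A real plane cannot meet every complex line nontrivially, so $\phi\neq0$. By compactness, $|A|+|B|+|C|\asymp1$. Projection to the $w$-plane gives $\|h_\zeta^{-1}v\|\geq U|\phi(\zeta)|$. The left side changes by a bounded factor when $\zeta$ moves by $1/U$, so
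\[
\|h_\zeta^{-1}v\|\gg U|\phi(\zeta)|+|\nabla\phi(\zeta)|+|A|/U.
\]
This is $\gg1$ if $|A|$ is small, and otherwise it is $\gg|\zeta-\zeta_0|+1/U$ for some $\zeta_0$. This proves \eqref{eq:linearEMM}.

Write $\mathcal A\phi(g)=\int\phi(gh_\zeta)\,d\zeta$. If the primitive sublattice attaining $\alpha_i(g)$ also attains $\alpha_i(gh_\zeta)$ for every $\zeta$, we apply \eqref{eq:linearEMM}. If not, two distinct primitive sublattices of rank $i$ have covolume $O_U(1/\alpha_i(g))$. Passing to their sum and intersection gives $\alpha_i^2\ll_U\max_{j\geq1}\alpha_{i-j}\alpha_{i+j}$. Hence, for some $C_U\geq1$,
\[
\mathcal A\alpha_1^2\leq O(\log U)\alpha_1^2+C_U\alpha_2,\qquad\mathcal A\alpha_2^2\leq O(\log U)\alpha_2^2+C_U(\alpha_1^2+1).
\]
It follows that $\Xi=C_U^{-1}\alpha_2^2+\alpha_1^2+C_U^3\asymp_U\alpha^2$ satisfies $\mathcal A\Xi\leq O(\log U)\Xi$. By \eqref{eq:compose}, $\mathcal A^j$ averages over the elements $\bn(\zeta)\bd(U^{j/2})$ against a density which is at least $1$ on $[1/2,1]^2$. Choose $U$ so that $O(\log U)\leq U^\eps$, choose $j$ with $U^j\asymp_UY$, and cover the unit disc by translates of this square.
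\end{proof}

Let $F_H(g)$ be the supremum of $\Theta(g,f_{H,a})$ over smooth $a$ supported in $[-1,1]^2$ with $\|a\|_{C^5}\leq1$. If $a_0\in C_c^\infty$ equals $1$ on $[-1,1]^2$, then Fourier inversion gives
\begin{equation}\label{eq:Fourier}
F_H(g)\ll\int_{\mr^2}\Theta(g\tau_y,f_{H,a_0})(1+|y|)^{-5}dy
\end{equation}
with an absolute constant, where $\tau_y$ is translation by $(0,y/H)$. In particular $F_H\ll H\alpha^{1/2}$. The next result says that $F_H$ is essentially bounded in $L^{32}$, once it is divided by an $\ell^4$ average of the sizes of its pieces at any smaller scale.

\begin{myprop}\label{prop:theta}
For each $\eps>0$ there are constants $U\geq2$ and $C$ with the following property. Let $H_0\geq1$, let $W$ be a power of $U$, and put $H=H_0W^{3/2}$. Define
\begin{gather*}
b(g)=\sup\big\{F_{H_0}(g\omega)+H_0^{-1}\alpha(g\omega)^{1/2}:\ \omega\in G,\ \|\dot\omega-1\|\leq CH_0^{-2}\big\},\\
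\beta(g)^4=W^{-2}\sum_{\eta\in W^{-1}\mz^2,\ |\eta|\leq3}b(g\bh(\eta,W))^4.
\end{gather*}
Then $\int_{\Gamma\backslash G}(F_H/\beta)^{32}\ll_\eps W^\eps$.
\end{myprop}
\begin{proof}
Let $U$ be a large power of $2$, and put $H_j=H_0U^{3j/2}$. The letters $n,n_1,n_2,\dots$ will run over $\mz^2\cap[-U,U]^2$. Let $b_j$ be defined like $b$, but with the condition
\[
\log(1+\|\dot\omega-1\|)\leq C_UH_0^{-2}\sum_{1\leq i\leq j}U^{-2i},
\]
where $C_U$ is large. The left side is subadditive in $\omega$, and $b_j\leq b$ for a suitable $C$. Put
\[
\beta_j(g)^4=\Av_{n_1,\dots,n_j}b_j\big(g\bh(n_1U^{-1}+\dots+n_jU^{-j},U^j)\big)^4,\qquad\mathcal M_j=\|F_{H_j}/\beta_j\|_{32}.
\]
These weights depend only on $\dot g$, and $\mathcal M_0\leq1$. Each $\eta$ has at most $9^j$ representations as $\sum n_iU^{-i}$, so $\beta_j\leq2^j\beta$ when $W=U^j$. It therefore suffices to show, for every $\eps>0$, that
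\begin{equation}\label{eq:recursion}
\mathcal M_j\leq C_\eps U^\eps\mathcal M_{j-1}+O_U(1),
\end{equation}
with $C_\eps$ independent of $U$.

Write $H=H_j$, $g_n=u_{n/U}\bd(\sqrt U)$, $\chi_n(\eta)=\chi(U\eta-n)$, and $a_0=\sum_n\chi_n$. Fix $g$ and a choice of $\rho(g)$. For $P\in\cV_4$ let
\[
\phi_n(P)=\sum_{m\in\mz^2}\big(\rho(g)f_{H,e(P)\chi_n}\big)(m).
\]
The spectrum of $\phi_n$ consists of functionals $P\mapsto P(\eta)$ with $\eta\in\operatorname{supp}\chi_n$. Fix a band-limited Schwartz function $\varphi$ with $|\varphi|\geq1$ on the unit ball. After a fixed affine change of $\eta$, the functions $\phi_n(P)\varphi(P/U^4)$ are admissible, with $\delta\asymp1/U$. By \eqref{eq:renorm} and \eqref{eq:linearize},
\begin{align*}
U|\phi_n(P)|&\ll F_{H_{j-1}}(gg_Pg_n)+O_U(H^{-1}\alpha(g)^{1/2})&&\text{for }\|P\|\leq U^5,\\
U|\phi_n(P)|&\ll(1+\|P\|)^5F_{H_{j-1}}(gg_n)&&\text{for all }P.
\end{align*}
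Let $\varkappa$ be the measure $U^{-48}|\varphi(P/U^4)|^{32}dP$ on $\|P\|\leq U^5$, plus a unit mass at $P=0$. It has total mass $O(1)$. By the second bound and the decay of $\varphi$, the point mass accounts for the range $\|P\|>U^5$. Proposition \ref{prop:dec} and \eqref{eq:linearize} thus give
\begin{multline}\label{eq:step}
\Big(\fint_{\|P\|\leq U^4}\Theta(gg_P,f_{H,a_0})^{32}dP\Big)^{1/32}\\
\leq C_\eps U^\eps\Big(\Av_n\|F_{H_{j-1}}(gg_Pg_n)\|_{L^{32}(\varkappa)}^{32/9}\Big)^{9/32}+O_U\big(H^{-1}\alpha(g)^{1/2}\big).
\end{multline}

Let $B_n=\sup_{\|P\|\leq U^5}\beta_{j-1}(gg_Pg_n)$ and $B=\inf_{\|P\|\leq U^4}\beta_j(gg_P)$. For $\|P\|,\|P'\|\leq U^5$ and $|\eta|\leq3$,
\[
\big\|\bh(\eta,U^j)^{-1}\dot g_P^{-1}\dot g_{P'}\bh(\eta,U^j)-1\big\|\ll_UU^jH^{-2}=U^{-2j}H_0^{-2}.
\]
By \eqref{eq:compose} and the definition of $b_j$, it follows that $(\Av_nB_n^4)^{1/4}\leq B$. By \eqref{eq:alpha} we have $\alpha(g)\ll_UU^j\alpha(gg_P\bh(\eta,U^j))$, so $H^{-1}\alpha(g)^{1/2}\ll_UB$. Since $9/32=1/4+1/32$, H\"older's inequality turns \eqref{eq:step} into
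\[
\fint_{\|P\|\leq U^4}\Big(\frac{\Theta(gg_P,f_{H,a_0})}{\beta_j(gg_P)}\Big)^{32}dP\ll_\eps U^{32\eps}\Av_n\int\Big(\frac{F_{H_{j-1}}}{\beta_{j-1}}\Big)^{32}(gg_Pg_n)\,d\varkappa(P)+O_U(1).
\]
Integrate over $g\in\Gamma\backslash G$. The invariance of the measure and \eqref{eq:Fourier} give \eqref{eq:recursion}.
\end{proof}

\section{Heights and spacing of the pieces}
Fix a small $\eps>0$, and write $A\lessapprox B$ for $A\ll T^{O(\eps)}B$. Let $T^{3/10}\leq M\leq T^{1/2+\eps}$, and set
\[
\sigma=T^{-1/5},\qquad H=\sigma^{-1},\qquad N=M\sigma,\qquad\kappa=T/M^2,\qquad\Lambda=\min(M,\sigma^{-2}).
\]
We restrict $t$ to a subinterval of $[T,2T]$ of length $T^{1-3\eps}$. Cover the set of $(z,t/T)$ by a grid of cubes $\cB$ of side $\sigma^3$. Let $m_0$ run over the points of $N\mz^2$ with $M/8\leq|m_0|\leq8M$. Let $\ell$ run over the points of $N^{-1}\mz^2$ with $|\ell|\leq C_1\Lambda/M$, where $C_1$ is a large constant.

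Given $(\cB,m_0,\ell)$, let $(z,t/T)$ be the center of $\cB$, write $\psi=\psi_{z,t}$, and put
\[
v=L_zm_0,\qquad\zeta=-\frac t{\pi v^2},\qquad\sigma_t=\sigma(\pi T/t)^{1/3},\qquad\mu=\frac{v\sigma_t}H.
\]
Then $|\zeta|\asymp\kappa$ and $|\mu|\asymp M\sigma^2=(\kappa\sigma)^{-1/2}$. Let $g_z$ be the element with $\rho(g_z)f=f\circ L_z$. Define $g=g(\cB,m_0,\ell)\in G$ by
\begin{equation}\label{eq:gdef}
g(0)=(m_0,\nabla\psi(m_0)+\ell),\qquad\dot g=g_z\bn(\zeta)\bd(\mu)\bn'(\sigma_t/2).
\end{equation}
When $L_zx=v(1+\sigma_t\eta)$ with $\eta$ bounded, $\psi(x)$ is the sum of its quadratic Taylor polynomial, $H^2\re(\eta^3/3-\sigma_t\eta^4/4)$, and a flat function of $\eta$. This is because $T\sigma^5=1$. So by Lemma \ref{lemma:caps}, for each flat $a$ with bounded support there is a cap $f$ of size $H$ such that
\begin{equation}\label{eq:piece}
\Big|\frac1N\sum_ma\Big(\frac{m-m_0}N\Big)e(\psi(m)+\ell\cdot m)\Big|=\Theta(g,f).
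\end{equation}
The same expansion shows that $g$ and $g^{-1}$ carry the regions
\begin{equation}\label{eq:tubes}
\{x\ll H,\ Hw-x^2\ll1\}\quad\text{and}\quad\{x-m_0\ll N,\ \xi-\nabla\psi(x)-\ell\ll N^{-1}\}
\end{equation}
into one another, after enlarging the implied constants.

Let $\Omega_0=\{\omega:\|\dot\omega-1\|\leq H^{-2},\ |\omega(0)|\leq H^{-1}\}$ and $\Omega=\bigcup_{|\eta|\leq1}u_\eta\Omega_0$. The set $\Omega_0$ has measure $\asymp H^{-24}$, and $\gg H^4$ of these translates are disjoint. Hence
\begin{equation}\label{eq:volume}
\operatorname{vol}\Omega\gg H^{-20}.
\end{equation}
The elements of $\Omega$ and their inverses preserve caps of size $H$, as well as the first region in \eqref{eq:tubes}, up to the implied constants.

Apply Proposition \ref{prop:theta} with $W$ the largest power of $U$ not exceeding $\min(N,H^{2/3})$, and with $H_0=HW^{-3/2}$. Letting $n\in\mz^2$ range over $|n|\leq T^\eps$, put
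\[
\mathcal F(h)=1+\max_n(F_H/\beta)(hu_n),\qquad\beta^*(\cB,m_0)=1+\sup_{\omega\in\Omega}\max_n\beta(g\omega u_n).
\]
The latter does not depend on $\ell$. Splitting the amplitude of a cap $f$ by the functions $\chi(\eta-n)$ gives $\Theta(h,f)\ll_A\sum_{n\in\mz^2}(1+|n|)^{-A}F_H(hu_n)$. We use this with $h=g\omega$ and the cap $\rho(\omega)^{-1}f$. Since $\alpha(g)\ll T$, the terms with $|n|>T^\eps$ are negligible by Lemma \ref{lemma:basic}. Thus, for every cap $f$ and every $\omega\in\Omega$,
\begin{equation}\label{eq:majorant}
\Theta(g,f)\ll\beta^*(\cB,m_0)\mathcal F(g\omega),\qquad\text{where}\qquad\int_{\Gamma\backslash G}\mathcal F^{32}\lessapprox1.
\end{equation}

\begin{mylemma}\label{lemma:heights}
For each $\cB$ we have $\Av_{m_0}\beta^*(\cB,m_0)^4\lessapprox1$. If $M\geq T^{2/5}$, then also $\Av_{m_0}\alpha(g)^2\lessapprox1$.
\end{mylemma}
\begin{proof}
Consider the elements $h$ at which $F_{H_0}$ and $\alpha$ are evaluated in the definition of $\beta^*$. We have $W\gg T^{1/10}$, so $T^{2\eps}WH^{-2}\ll H_0^{-2}$. Hence these elements satisfy $\dot h=\dot g\,\bh(\eta,W)(1+O(H_0^{-2}))$, where $\eta\ll T^\eps$ runs over part of a translate of $W^{-1}\mz^2$. With $c=1+\sigma_t\eta$, matrix multiplication gives
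\[
\dot g\,\bh(\eta,W)=g_z\bn(\zeta')\bd(c\mu\sqrt W)\bn'\Big(\frac{\sigma_t}{2cW}\Big),\qquad\zeta'=\zeta+\frac{2\eta}{c\mu^2}.
\]
Also $\sigma/W\ll W^3\sigma^2=H_0^{-2}$. Therefore
\begin{equation}\label{eq:hdot}
\dot h=g_z\bn(\zeta')\bd(c\mu\sqrt W)\big(1+O(H_0^{-2})\big).
\end{equation}
Note that $\alpha(g_z\bn(\zeta'))\ll1$ for all $\zeta'\in\mc$.

Suppose that $M\leq T^{1/3}$. Then $W\asymp N$ and $|\mu|\sqrt W\asymp H_0^{-1}$, so $\alpha(h)\ll H_0^2$. By Lemma \ref{lemma:caps} the last factor in \eqref{eq:hdot} preserves caps of size $H_0$. The other factors act by linear substitutions and multiplication by a phase. So $\rho(h)f_{H_0,a_0}(x)\ll(1+|x-x_0|)^{-10}$ for some $x_0$, and $F_{H_0}(h)\ll1$ by \eqref{eq:Fourier}. In this case $\beta^*\ll1$.

Suppose that $M>T^{1/3}$. Then $H_0\asymp1$, so $F_{H_0}\ll\alpha^{1/2}$, and $Y=W/(\kappa\sigma)\gg1$. The function $\alpha_Y(\zeta')=\alpha(g_z\bn(\zeta')\bd(\sqrt Y))$ is comparable to $\alpha(h)$, and changes by a bounded factor when $\zeta'$ moves by $1/Y$. The points $\zeta'$ are $\gg1/Y$ apart, and lie in a disc $D(m_0)$ of center $\zeta$ and radius $O(T^\eps\kappa\sigma)$. Hence
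\[
\beta^*(\cB,m_0)^4\ll(\kappa\sigma)^{-2}\int_{D(m_0)}\alpha_Y^2.
\]
As $m_0$ varies, these discs lie in $|\zeta'|\ll\kappa$ and overlap $\lessapprox1$ times. Since $\kappa\geq T^{-2\eps}$, Lemma \ref{lemma:EMM} gives the first assertion. If $M\geq T^{2/5}$, the same argument with $Y=1/(\kappa\sigma)\geq1$ gives the second.
\end{proof}

Let $\nu(\cB,m_0)$ be the maximum over $\ell$ of the number of quadruples $(\gamma,\tilde\cB,\tilde m_0,\tilde\ell)$, with $\gamma\in\Gamma$, such that
\[
\gamma g\Omega\cap\tilde g\Omega\neq\emptyset,\qquad g=g(\cB,m_0,\ell),\quad\tilde g=g(\tilde\cB,\tilde m_0,\tilde\ell).
\]
\begin{mylemma}\label{lemma:spacing}
For each $\cB$ we have $\Av_{m_0}\nu(\cB,m_0)\lessapprox1$.
\end{mylemma}
\begin{proof}
Write $\gamma=\tilde g\tilde\omega\omega^{-1}g^{-1}$ with $\omega,\tilde\omega\in\Omega$. By \eqref{eq:gdef},
\[
\dot\gamma=g_{\tilde z}\bn(\tilde\zeta)\bd(\tilde\mu)\,\mathbf k\,\bd(\mu)^{-1}\bn(-\zeta)g_z^{-1},
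\]
where $\mathbf k$ is bounded and its upper right block is $(\sigma_{\tilde t}-\sigma_t)/2+O(\sigma^2)\ll\sigma T^{-3\eps}$. The upper right block of $\dot\gamma$ is therefore $O(T^{-3\eps}/\kappa)=O(T^{-\eps})$. Being integral, it vanishes. Consequently
\[
\gamma(x,\xi)=\big(A(x+h),\ {}^t\!A^{-1}(\xi+Bx+k)\big),
\]
where $A\in GL_2(\mz)$ is bounded, $B$ is an integral symmetric matrix, and $h,k\in\mz^2$. Fix one of the $O(1)$ possible $A$. Replacing $Q_{\tilde z},\tilde m_0,\tilde\ell$ by $Q_{\tilde z}\circ A,\ A^{-1}\tilde m_0,\ {}^t\!A\tilde\ell$ changes their sizes and spacings only by bounded factors. We may thus assume that $A=1$.

By \eqref{eq:tubes}, $\tilde m_0=m_0+h+O(N)$, and the function
\[
\phi(x)=\psi_{\tilde z,\tilde t}(x+h)-\psi(x)-\tfrac12x\cdot Bx+(\tilde\ell-\ell-k)\cdot x
\]
has gradient $O(1/N)$ for $|x-m_0|\leq N$. Its fifth derivatives are $O(T/M^5)=O(N^{-5})$. Taylor's formula now gives
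\begin{equation}\label{eq:jets}
\nabla^j\phi(m_0)\ll N^{-j},\qquad1\leq j\leq4.
\end{equation}

Define real-linear maps $\mr^2\to\mc$ by $\lambda(y)=ML_zy/L_zm_0$ and $\tilde\lambda(y)=ML_{\tilde z}y/L_{\tilde z}(m_0+h)$. They have the same orientation, and they and their inverses are bounded. The term of degree $j\geq1$ in the Taylor series of $\psi(m_0+y)$ is $(-1)^{j-1}t\re\lambda(y)^j/(\pi jM^j)$. So the cases $j=3,4$ of \eqref{eq:jets} say that
\[
\re(\tilde t\tilde\lambda^3-t\lambda^3)\ll T\sigma^2,\qquad\re(\tilde t\tilde\lambda^4-t\lambda^4)\ll T\sigma,
\]
coefficient by coefficient. The stabilizer of the cubic form $\re\eta^3$ in $GL_2^+(\mr)$ is the group of cube roots of unity, and so its orbit map is a local diffeomorphism. Write $\tilde t=(1+\vartheta)^3t$. The first condition gives $(1+\vartheta)\tilde\lambda=\varpi\lambda+O(\sigma^2)$ with $\varpi^3=1$. The second then forces $\varpi=1$ and $\vartheta\ll\sigma$. In particular $\tilde z=z+O(\sigma^2)$. Using $\tilde\lambda(m_0+h)=\lambda(m_0)$ and the case $j=2$ of \eqref{eq:jets}, we conclude that
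\begin{equation}\label{eq:hB}
h=\vartheta m_0+O(M\sigma^2),\qquad B=\vartheta\,\psi''(m_0)+O(\kappa\sigma^2),\qquad\vartheta\ll\sigma.
\end{equation}
Here $\psi''$ is the Hessian matrix. It is even and homogeneous of degree $-2$, and $\|\psi''(m_0)\|\asymp\kappa$.

It suffices to count the pairs $(h,B)$. Indeed, once they are given, the case $j=2$ of \eqref{eq:jets} and Lemma \ref{lemma:Hessian} determine $(\tilde z,\tilde t/T)$ to within $O(N^{-2}/\kappa)=O(\sigma^3)$. This leaves $O(1)$ choices for $\tilde\cB$ and $\tilde m_0$, and then the case $j=1$ leaves $O(1)$ choices for $\tilde\ell$ and $k$.

Suppose first that $M\leq T^{2/5}$, so that $M\sigma^2\leq1$. We also have $\kappa\sigma^2\leq1$, because $M\geq T^{3/10}$. The range $\vartheta\ll\sigma^2$ gives $O(1)$ pairs for each $m_0$. Consider a dyadic range $|\vartheta|\asymp\Delta$, with $\Delta/\sigma^2$ large. There are $O(\Delta^2M^2)$ possible $h$, all nonzero. Each determines the direction of $\pm m_0$ to within $O(\sigma^2/\Delta)$. So $B$ is a nonzero integral matrix of size $\Delta\kappa$ within $O(1)$ of the line $\mr\psi''(h)$, and there are $O(\Delta\kappa)$ of these. The ratio $|h|/\|B\|$ then determines $|m_0|^3$ with relative error $O(\sigma^2/\Delta)$. As $M\sigma^2/\Delta\gg N$, each pair occurs for a proportion $O(\sigma^4/\Delta^2)$ of the $m_0$. The average number of pairs in this range is thus
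\[
\ll\Delta^2M^2\cdot\Delta\kappa\cdot\sigma^4\Delta^{-2}=\Delta T\sigma^4=\Delta/\sigma.
\]
The sum over dyadic $\Delta\ll\sigma$ is $O(1)$.

Now suppose that $M>T^{2/5}$. Then $B\ll\kappa\sigma\leq1$. Fix one of the $O(1)$ possible $B$. By \eqref{eq:hB}, this determines $\vartheta$ to within $O(\sigma^2)$, and $h$ to within $O(M\sigma^2)$. Euler's identity gives $\nabla\psi(x)=-\psi''(x)x$, and likewise for $\psi_{\tilde z,\tilde t}$. Since $\ell,\tilde\ell\ll1/(M\sigma^2)$, the cases $j=1,2$ of \eqref{eq:jets} imply
\[
\psi''(m_0)h+Bh+k+2Bm_0\ll1/(M\sigma^2).
\]
Subtracting two solutions $(h,k)$ produces $h',k'\in\mz^2$ with $h'\ll|\mu|$ and $k'-\psi''(m_0)h'\ll1/|\mu|$. By \eqref{eq:gdef}, this says that $\dot g^{-1}(h',k')\ll1$. Hence $\nu(\cB,m_0)\ll\alpha(g)$, and Lemma \ref{lemma:heights} completes the proof.
\end{proof}

\section{Completion of the proof}
By Lemmas \ref{lemma:AFE} and \ref{lemma:short}, the estimate \eqref{eq:discrete} will follow from
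\begin{equation}\label{eq:goal}
\sum_r|S_M(z_r,t_r)|^{32}\lessapprox T^{10},\qquad T^{3/10}\leq M\leq T^{1/2+\eps}.
\end{equation}
At the cost of a factor $T^{3\eps}$, we restrict $t$ as in the previous section. Fix a cube $\cB$ with center $(z,t/T)$. Define $\Psi_0(x)\in\mr^3$ to be the gradient of $T^{-1}\psi_{z,t}(x)$ with respect to $(z,t/T)$. Let $a_1$ be a fixed smooth function, supported in $1/4\leq|x|\leq4$ and equal to $1$ on $1/2\leq|x|\leq2$. For $(X,X')\in\mr^3\times\mr^2$ put
\[
f(X,X')=\frac1M\sum_ma_1\Big(\frac mM\Big)e\Big(\psi_{z,t}(m)+X\cdot\Psi_0\Big(\frac mM\Big)+X'\cdot\frac mM\Big).
\]

Write $r\in\cB$ if $(z_r,t_r/T)\in\cB$. The corresponding points $X_r=(T(z_r-z),t_r-t)$ are $\gg1$ apart and have size $O(\sigma^{-2})$. Since $T\sigma^6\leq1$, the function $(\psi_{z_r,t_r}-\psi_{z,t})(Mx)-X\cdot\Psi_0(x)$ is a constant plus a flat function whenever $|X-X_r|\leq1$. Absorb it into the weight of $S_M$, and apply Fourier inversion to that weight. This gives
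\[
\sum_{r\in\cB}|S_M(z_r,t_r)|^{32}\ll\int_{|X|\ll\sigma^{-2}}\int_{|X'|\leq T^\eps}|f|^{32}+T^{-10}\ll\Lambda^2\sigma^{-6}\fint_B|f|^{32}+T^{-10},
\]
where $B\subset\mr^5$ is a ball about the origin of radius $\asymp\sigma^{-2}$. In the last step we used that $f$ is periodic in $X'$ modulo $M\mz^2$, so that $B$ contains $\gg(\sigma^{-2}/\Lambda)^2$ copies of the region of integration.

Let $f_{m_0}$ be the part of $f$ cut out by $\chi((m-m_0)/N)$. By Lemma \ref{lemma:Hessian}, Corollary \ref{coro:quadratic} applies to $f=\sum_{m_0}f_{m_0}$, with $\Psi(x)=(\Psi_0(x),x)$. For $(X,X')\in2B$, the phase $X\cdot\Psi_0(m/M)+X'\cdot m/M$ is the sum of its linear Taylor polynomial at $m_0$ and a flat function of $(m-m_0)/N$. Reduce the slope modulo $\mz^2$ and round it to a point $\ell\in N^{-1}\mz^2$. Then $\ell\ll\Lambda/M$, and each $\ell$ arises on a proportion $O((\Lambda\sigma)^{-2})$ of $2B$. By \eqref{eq:piece}, \eqref{eq:volume}, and \eqref{eq:majorant},
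\[
\fint_{2B}|f_{m_0}|^{32}\ll\sigma^{32}(\Lambda\sigma)^{-2}H^{20}\beta^*(\cB,m_0)^{32}Z(\cB,m_0),\qquad Z(\cB,m_0)=\sum_\ell\int_{g(\cB,m_0,\ell)\Omega}\mathcal F^{32}.
\]
Collecting the powers of $\sigma$, we obtain
\[
\sum_{r\in\cB}|S_M(z_r,t_r)|^{32}\lessapprox\sigma^{-52}\Big(\Av_{m_0}(\beta^*)^2Z^{1/16}\Big)^{16}+T^{-10}.
\]
By H\"older's inequality and Lemmas \ref{lemma:heights} and \ref{lemma:spacing},
\[
\Big(\Av_{m_0}(\beta^*)^2Z^{1/16}\Big)^{16}\leq\Big(\Av_{m_0}(\beta^*)^4\Big)^8\Big(\Av_{m_0}\nu\Big)\Big(\Av_{m_0}\frac Z\nu\Big)\lessapprox\sigma^2\sum_{m_0}\frac{Z(\cB,m_0)}{\nu(\cB,m_0)}.
\]
If a point of $G$ lies in exactly $j$ of the sets $\gamma g(\cB,m_0,\ell)\Omega$, then each of these sets has $\nu(\cB,m_0)\geq j$. Summing over the $O(\sigma^{-9})$ cubes therefore gives
\[
\sum_r|S_M(z_r,t_r)|^{32}\lessapprox1+\sigma^{-50}\int_{\Gamma\backslash G}\mathcal F^{32}\lessapprox T^{10}.
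\]
This proves \eqref{eq:goal}, and hence \eqref{eq:discrete}. To deduce \eqref{eq:moment}, cut $[T,2T]$ into intervals of length one (the last may be shorter), choose for each a point $(z_r,t_r)$ at which $|E|$ is largest, and treat the odd and even intervals separately.

\begin{proof}[Proof of Corollary \ref{coro:main}]
The bound \eqref{eq:pointwise} is the case $R=1$ of \eqref{eq:discrete}, and (1) follows from \eqref{eq:moment} by Chebyshev's inequality. For (2), let $9/32<\theta'<\theta$. For each large $T=2^j$, choose a maximal well spaced set of points at which $|E(z,1/2+it)|>T^{\theta'}$. By \eqref{eq:discrete} it has $O(T^{10-32\theta'+\eps})$ members. The discs of radius $1/T$ about its points $z_r$ cover each exceptional $z\in K$ for infinitely many $j$. So the exceptional points of $K$ have dimension at most $10-32\theta'$. Let $\theta'\to\theta$, and exhaust $\mh$ by compact sets.
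\end{proof}

\end{document}
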